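\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,a4wide,enumerate,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Core}{\mathscr{D}}
\newcommand{\Dom}{\mathscr{H}}
\newcommand{\Tw}{\mathcal{T}}
\newcommand{\pair}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sfl}{sf}
\DeclareMathOperator{\rmax}{max}
\DeclareMathOperator{\rmin}{min}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remin}[thm]{Reminder}
\numberwithin{equation}{section}

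\begin{document}

\title[The Sobolev threshold for Lipschitz rigidity]{The Sobolev threshold in Lipschitz rigidity for scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed connected spin manifold of dimension $n\geq3$ with a bounded, possibly discontinuous Riemannian metric of class $W^{1,p}$ and distributional scalar curvature at least $n(n-1)$. We show that if $p>3-\frac2n$, then every area-nonincreasing Lipschitz map of non-zero degree to the unit $n$-sphere is a metric isometry. This was known for $p>n$. The exponent cannot be lowered: for $2\le p<3-\frac2n$, every closed $n$-manifold carries arbitrarily large metrics of this kind. For continuous metrics we prove rigidity for all $p>2$.

The main point is that, above the threshold, a lower scalar curvature bound forces the Dirac operator to be essentially self-adjoint. The counterexamples are built from a self-similar metric and are singular along Cantor sets.
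\end{abstract}

\maketitle

\section{Introduction}

A positive lower bound on scalar curvature limits the size of a Riemannian manifold, and the manifolds which attain the limit tend to be rigid; see Gromov \cite{Gro} for a survey. The model result concerns the unit sphere $\Sph^n\subset\R^{n+1}$ with its round metric $g_0$. In this paper, $M$ is always a closed connected smooth manifold of dimension $n\ge3$.

\begin{thm}[Llarull \cite{Lla}]\label{Llarull}
Suppose that $M$ is spin and that $g$ is a smooth metric on $M$ with $\scal_g\ge n(n-1)$. Then every smooth map $f\colon M\to\Sph^n$ of non-zero degree with $|\Lambda^2df|\le1$ is an isometry.
\end{thm}

Answering a question of Gromov, Cecchini--Hanke--Schick \cite[Theorem A]{CHS} extended this, for even $n$, to Lipschitz maps and to metrics of class $W^{1,p}$ with $p>n$. The curvature bound is then understood in the distributional sense of Lee--LeFloch \cite{LL}. For $1$-Lipschitz maps, all dimensions were treated by Lee--Tam \cite{LT} and, for smooth metrics, by B\"ar \cite{Bar}. The area-nonincreasing case in odd dimensions, again with $p>n$, was completed by Cecchini--Hanke--Schick--Sch\"onlinner \cite{CHSS}.

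The theorem of Lee--Tam applies to uniform limits of smooth metrics with $\scal\ge n(n-1)$. By a recent smoothing theorem of Lee--Litzinger--Simon \cite{LLS} for $L^\infty\cap W^{1,n}$-metrics, it therefore covers $1$-Lipschitz maps and continuous metrics of class $W^{1,n}$. As pointed out in \cite{LLS}, examples of Cecchini--Frenck--Zeidler \cite{CFZ} show that there is no such smoothing theorem for $L^\infty\cap W^{1,p}$-metrics with $p<n$ in general. There are also versions of Theorem \ref{Llarull} for metrics which are smooth outside a small set, see \cite{CLZ,CHSS,Sch,WWX}.

Distributional scalar curvature is defined as soon as $p\ge2$. We determine how far rigidity extends into the range $2\le p\le n$.

\begin{remin}
Let $\gamma$ be a smooth metric on $M$. A \emph{bounded metric} is a measurable symmetric $2$-tensor $g$ with $C^{-1}\gamma\le g\le C\gamma$ a.e.\ for some $C\ge1$. Following De Cecco--Palmieri \cite{DP}, it defines a distance
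\[
d_g(x,y)=\sup\{u(x)-u(y)\mid u\colon M\to\R\text{ Lipschitz},\ |du|_g\le1\text{ a.e.}\}.
\]
For continuous $g$ this is the Riemannian distance. The class of Lipschitz maps on $M$ does not depend on the bounded metric. A Lipschitz map $f\colon (M,g)\to\Sph^n$ is \emph{area-nonincreasing} if the operator norm of $\Lambda^2d_xf$ is at most $1$ for almost all $x$.
\end{remin}

\begin{dfn}\label{adm}
A bounded metric $g$ on $M$ is \emph{weakly admissible} if
\begin{enumerate}[(i)]
\item $g\in W^{1,p}$ for some $p>3-\frac2n$, or
\item $g$ is continuous and $g\in W^{1,p}$ for some $p>2$.
\end{enumerate}
\end{dfn}

For example, bounded $W^{1,3}$-metrics are weakly admissible in every dimension. They need not be continuous at any point. Our main result is the following.

\begin{thmx}\label{A}
Suppose that $M$ is spin and that $g$ is a weakly admissible metric on $M$ with $\scal_g\ge n(n-1)$ in the distributional sense. Let $f\colon(M,g)\to\Sph^n$ be an area-nonincreasing Lipschitz map of non-zero degree.

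Then $f$ is a bi-Lipschitz homeomorphism with $f^*g_0=g$ a.e., and $f\colon (M,d_g)\to\Sph^n$ is a metric isometry.
\end{thmx}

Below the exponent $3-\frac2n$, lower scalar curvature bounds restrict neither the size nor the topology of $M$.

\begin{thmx}\label{B}
Let $2\le p<3-\frac2n$ and let $\gamma$ be any smooth metric on $M$.

Then there is a bounded $W^{1,p}$-metric $g\ge\gamma$ with $\scal_g\ge n(n-1)$ in the distributional sense. It is smooth outside a Cantor set of Minkowski dimension less than $n-p$.
\end{thmx}

Taking $M=\Sph^n$, $\gamma=4g_0$ and $f=\mathrm{id}$, we see that Theorem \ref{A} becomes false, in each dimension $n\ge3$, if $3-\frac2n$ is replaced by a smaller number.

\begin{rem}
\begin{enumerate}[(a)]
\item We do not settle the two borderline cases, namely bounded metrics with $p=3-\frac2n$ and continuous metrics with $p=2$.
\item The singular sets in Theorem \ref{B} can have dimension smaller than any given number above $n-3+\frac2n$. This complements the positive mass theorem of Khuri--Wang--Wang \cite{KWW} for bounded metrics with singular sets of dimension less than $n-3+\frac2n$; see also \cite{BZ,WWX}.
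\item Wang--Wang--Xie--Zhu \cite{WWXZ} recently removed the spin condition from Theorem \ref{Llarull} for $1$-Lipschitz maps. In case (ii) of Definition \ref{adm} and for $1$-Lipschitz $f$, Proposition \ref{smoothing} and the method of \cite{LT} reduce Theorem \ref{A} to the smooth statement without using spinors. Our proof in the general case needs the spin condition.
\end{enumerate}
\end{rem}

The paper is organised as follows. Section \ref{sec:iso} adapts the use of quasiregular maps in \cite{CHS} to discontinuous metrics. In Section \ref{sec:scal} we approximate $g$ by smooth metrics which violate the curvature bound only by a term that is small in an integral norm.

Section \ref{sec:dirac} contains the central step. The usual elliptic theory for the Dirac operator requires the connection coefficients to multiply $W^{1,2}$ into $L^2$. This holds for $p\ge n$, and in LeFloch's recent work \cite{LeF} it is imposed, up to conformal changes, as a hypothesis. It can fail for weakly admissible metrics. We deduce essential self-adjointness from the curvature bound instead, by solving a nonlinearly damped Dirac equation for the approximating metrics. The exponent $3-\frac2n$ comes from the constant in the refined Kato inequality.

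Since the curvature bound is needed for self-adjointness, we cannot compute indices by deforming $g$ to a smooth metric. In Section \ref{sec:flow} we express $\deg f$ as a spectral flow by localising at Lebesgue points of $g$. Section \ref{sec:cantor} constructs the local model for Theorem \ref{B}, and both theorems are proved in Section \ref{sec:proofs}.

\section{A criterion for metric isometries}\label{sec:iso}

In \cite[Section 2]{CHS}, branch points are excluded by means of charts in which $f$ has small distortion. This requires $g$ to be continuous. We use the degree instead.

\begin{prop}\label{iso}
Let $M$ be oriented, let $g$ be a bounded metric, and let $f\colon M\to\Sph^n$ be a Lipschitz map with $|\deg f|=1$ whose differential is an orientation preserving isometry a.e.

Then $f$ is a bi-Lipschitz homeomorphism and a metric isometry.
\end{prop}

\begin{proof}
In oriented charts we locally have $|df|^n\le K\det df$ a.e.\ for some $K$, that is, $f$ is quasiregular. It is not constant on any open set, so it is an open map by Reshetnyak's theorem \cite[Theorem I.4.1]{Ric}. The area formula gives
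\[
\int_{\Sph^n}\#f^{-1}(y)\,dy=\int_Mf^*\vol_{g_0}=\vol(\Sph^n).
\]
As $f$ is onto, almost every point has exactly one preimage. If two points had the same image, openness would give a non-empty open set of points with at least two preimages. Hence $f$ is a homeomorphism.

Its inverse is quasiregular \cite[Corollary II.6.5]{Ric}, and hence of class $W^{1,n}$ and differentiable a.e. Since $f$ maps null sets to null sets, $d(f^{-1})=(df)^{-1}\circ f^{-1}$ a.e. This is bounded, so $f^{-1}$ is Lipschitz. Composition with $f$ now identifies the functions used to define $d_{g_0}$ with those used to define $d_g$.
\end{proof}

\section{Distributional scalar curvature and smoothing}\label{sec:scal}

Fix a smooth metric $\gamma$ on $M$. All Sobolev exponents are taken to be finite, and we write $a_-=\max(-a,0)$. A sequence converges \emph{boundedly in $W^{1,p}$} if it converges in $W^{1,p}$ and is bounded in $L^\infty$. For metrics we also require the inverses to be uniformly bounded. Every section of class $L^\infty\cap W^{1,p}$, and every bounded $W^{1,p}$-metric, is such a limit of smooth ones. We will often use the following consequence of dominated convergence.

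\begin{enumerate}[$(*)$]
\item If $a_j\to a$ in measure with a uniform bound, and $b_j\to b$ in $L^p$ (or weakly in $L^2$), then $a_jb_j\to ab$ in $L^p$ (or weakly in $L^2$).
\end{enumerate}

In local coordinates, the scalar curvature of a smooth metric is $\partial_kX^k+F$, where $X^k=g^{ij}\Gamma^k_{ij}-g^{ik}\Gamma^j_{ji}$ and $F$ is a quadratic form in $\partial g$ with coefficients depending smoothly on $g$. For a bounded $W^{1,2}$-metric $g$ and a function $u\in L^\infty\cap W^{1,2}$ supported in a chart, one sets
\[
\pair{\scal_g,u}=\int\Bigl(-X^k\,\partial_k\bigl(u\sqrt{\det g}\bigr)+Fu\sqrt{\det g}\Bigr)dx,
\]
see \cite{LL} and \cite[Section 3]{CHS}. By $(*)$, this is continuous in $(g,u)$ for bounded convergence in $W^{1,2}$. It is therefore independent of the coordinates and extends to all $u\in L^\infty\cap W^{1,2}(M)$ by a partition of unity.

For $\kappa\in\R$, we write $\scal_g\ge\kappa$ if $\pair{\scal_g,u}\ge\kappa\int u\,d\mu_g$ for all smooth $u\ge0$. By approximation, the inequality then holds for all non-negative $u\in L^\infty\cap W^{1,2}$.

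\begin{prop}\label{mollify}
Let $g$ be a bounded $W^{1,p}$-metric, $p\ge2$, with $\scal_g\ge\kappa$. Then there are smooth metrics $g_j\to g$, boundedly in $W^{1,p}$, such that
\[
\|(\scal_{g_j}-\kappa)_-\|_{L^{p/2}}\to0 .
\]
If $g$ is continuous, then also $g_j\to g$ uniformly.
\end{prop}

\begin{proof}
We mollify in a variable suggested by the Landau--Lifshitz form of the Einstein equations. Put $J=d\mu_g/d\mu_\gamma$ and $G=J^2g^{-1}$. In a $\gamma$-orthonormal frame, $\det G=(\det g)^{n-1}$, so $g\mapsto G$ is a fibrewise diffeomorphism between bundles of positive definite tensors. Modulo terms without second derivatives, a smooth metric satisfies
\[
\partial_a\partial_b(\det g\cdot g^{ab})\equiv\det g\,(g^{ab}g^{cd}-g^{ac}g^{bd})\,\partial_a\partial_bg_{cd}\equiv-\det g\cdot\scal_g .
\]
Hence
\begin{equation}\label{LL}
J^2\scal_g=-LG+Q(G),\qquad LG:=\nabla^\gamma_a\nabla^\gamma_bG^{ab},
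\end{equation}
where $Q(G)$ is a polynomial of degree at most two in $\nabla^\gamma G$ whose coefficients are smooth in $(x,G)$. By approximation, the given metric $g$ satisfies
\[
\pair{\scal_g,Ju}=\int_M\bigl(-G^{ab}\nabla^\gamma_a\nabla^\gamma_bu+Q(G)u\bigr)d\mu_\gamma,\qquad u\in C^\infty(M).
\]
Thus $LG\le w:=Q(G)-\kappa J^2$ as distributions, and $w\in L^{p/2}$.

Let $(\chi_i)$ be a finite partition of unity subordinate to charts. Let $G_{i,j}$ be the mollification of $G$ at scale $1/j$ in the $i$-th chart. In this chart $LG=\partial_a\partial_bG^{ab}+L'G$, where $L'$ is linear of first order with smooth coefficients. Mollifying the inequality $\partial_a\partial_bG^{ab}\le w-L'G$ gives $LG_{i,j}\le w+o(1)$ on the support of $\chi_i$. Here $o(1)$ denotes functions tending to zero in $L^{p/2}$.

Put $G_j=\sum_i\chi_iG_{i,j}$. The corresponding metrics $g_j$ converge to $g$ as claimed. The commutators $[L,\chi_i]$ have order one, so $\sum_i[L,\chi_i]G_{i,j}\to\sum_i[L,\chi_i]G=0$ in $L^p$. Hence $LG_j\le w+o(1)$. Moreover $Q(G_j)-\kappa J_j^2\to w$ in $L^{p/2}$ by $(*)$. Now \eqref{LL} gives $J_j^2(\scal_{g_j}-\kappa)\ge o(1)$.
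\end{proof}

For continuous metrics the error can be removed. The next result is due to Jiang--Sheng--Zhang \cite{JSZ} for $p>n$ and to Lee--Litzinger--Simon \cite{LLS} for $p=n$. We follow their use of the conjugate heat equation. Estimates like \eqref{small} and \eqref{energy} below, and the resulting pointwise bound for its solutions, also appear in \cite{LLS}. The gain comes from Proposition \ref{mollify}, thanks to which no derivative of these solutions has to be estimated.

\begin{prop}\label{smoothing}
Let $g$ be a continuous $W^{1,p}$-metric, $p>2$, with $\scal_g\ge\kappa$. Then $g$ is the uniform limit of a $W^{1,2}$-bounded sequence of smooth metrics with scalar curvature at least $\kappa$.
\end{prop}

\begin{proof}
We use the following result of Simon \cite{Sim}. For every small $\eps>0$ there is $\eps'=\eps'(n,\eps)\in(0,\eps)$ with this property: for each smooth metric $h$ there are $T>0$ and constants $C_l$ such that the Ricci--DeTurck flow with background $h$, starting from any smooth metric $\hat g$ with $|\hat g-h|\le\eps'$, exists smoothly on $[0,T]$ and satisfies
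\[
|\hat g(t)-h|\le\eps,\qquad|\nabla^l\hat g(t)|\le C_l\,t^{-l/2}.
\]
Norms and derivatives refer to $h$. The flow pulls back to a Ricci flow under a family of diffeomorphisms starting at the identity. Its equation has the form
\[
\partial_t\hat g=\hat g^{ab}\nabla_a\nabla_b\hat g+E,\qquad|E|\le c|\nabla\hat g|^2+C .
\]
Here and below $c$ depends only on $n$, and $C$ is independent of $j$ and $t$.

Fix $\eps=\eps(n)$ small and a smooth $h$ with $|g-h|<\eps'$. For large $j$, let $\hat g=g_j(t)$ be the flow starting at the metric $g_j$ of Proposition \ref{mollify}.

\medskip\noindent\underline{Step 1:} We show that
\begin{equation}\label{small}
\|g_j(t)-g\|_{L^\infty}+t\,\|\scal_{g_j(t)}\|_{L^\infty}\to0\qquad\text{as }(j,t)\to(\infty,0).
\end{equation}
Let $k$ be a smooth metric with $|k-h|\le\eps$. Since $\eps$ is small,
\[
(\partial_t-\hat g^{ab}\nabla_a\nabla_b)|\hat g-k|^2\le-|\nabla(\hat g-k)|^2+c\eps|\nabla\hat g|^2+C(k)\le C'(k).
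\]
The maximum principle gives $\limsup\|g_j(t)-k\|_{L^\infty}\le\|g-k\|_{L^\infty}$. Apply the interpolation inequality $\|v\|_{C^l}^2\le C\|v\|_{C^0}\|v\|_{C^{2l}}$ to $v=\hat g-k$. For $l=1,2$ it gives
\[
\limsup\ t^l\,\|\nabla^lg_j(t)\|^2_{L^\infty}\le C\|g-k\|_{L^\infty}
\]
with $C$ independent of $k$. Letting $k\to g$ proves \eqref{small}.

\medskip\noindent\underline{Step 2:} We show that
\begin{equation}\label{energy}
\sup_{t\le T}\|\nabla g_j(t)\|^2_{L^2}+\int_0^T\|\scal_{g_j(t)}\|_{L^2}^2\,dt\le C .
\end{equation}
Integration by parts and the bound $|\hat g-h|\le\eps$ give
\[
\|\nabla\hat g\|_{L^4}^2\le c\eps\|\nabla^2\hat g\|_{L^2},\qquad
\|\nabla^2\hat g\|^2_{L^2}\le\|\Delta\hat g\|_{L^2}^2+C\bigl(1+\|\nabla\hat g\|^2_{L^2}\bigr).
\]
Therefore
\begin{align*}
\frac{d}{dt}\|\nabla\hat g\|_{L^2}^2&\le-2\|\Delta\hat g\|^2_{L^2}+\|\Delta\hat g\|_{L^2}\bigl(c\eps\|\nabla^2\hat g\|_{L^2}+C\bigr)\\
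&\le-\|\nabla^2\hat g\|^2_{L^2}+C\bigl(1+\|\nabla\hat g\|^2_{L^2}\bigr).
\end{align*}
Gronwall's lemma and $|\scal_{\hat g}|\le C(1+|\nabla\hat g|^2+|\nabla^2\hat g|)$ imply \eqref{energy}.

\medskip\noindent\underline{Step 3:} Let $r=p/(p-2)$. By \eqref{small}, for small $\tau>0$ and all large $j$ we have $|\scal_{g_j(t)}|\le1/(4rt)$ on $(0,\tau]$. Pass to the associated Ricci flow, with scalar curvature $R$ and volume element $d\mu_t$. Solve $\partial_t\varphi=-\Delta\varphi+R\varphi$ backwards from an arbitrary smooth $\varphi(\tau)\colon M\to(0,1]$. By the maximum principle, $0<\varphi(t)\le(\tau/t)^{1/(4r)}$. Consequently
\[
-\frac d{dt}\int\varphi^r\,d\mu_t\le(r-1)\int|R|\varphi^r\,d\mu_t\le C(\tau/t)^{1/4}\|R(t)\|_{L^2}.
\]
By \eqref{energy} and the Cauchy--Schwarz inequality in $t$, we get $\|\varphi(0)\|_{L^r}\le C$. Furthermore $\frac d{dt}\int(R-\kappa)\varphi\,d\mu_t=2\int|\Ric|^2\varphi\,d\mu_t\ge0$, so H\"older's inequality at $t=0$ gives
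\[
\int(R(\tau)-\kappa)\,\varphi(\tau)\,d\mu_\tau\ge-C\|(\scal_{g_j}-\kappa)_-\|_{L^{p/2}} .
\]
As $\varphi(\tau)$ is arbitrary, $(\scal_{g_j(\tau)}-\kappa)_-\to0$ in $L^1$. A subsequence of $g_j(\tau)$ converges smoothly to a metric $g(\tau)$, and $\scal_{g(\tau)}\ge\kappa$. By \eqref{small} and \eqref{energy}, these metrics have the required properties as $\tau\to0$.
\end{proof}

\section{Dirac operators of weakly admissible metrics}\label{sec:dirac}

In this section and the next, $M$ is spin and $g$ is weakly admissible with $\scal_g\ge\kappa$ for some $\kappa\in\R$.

To treat even and odd $n$ together, let $W$ be an irreducible Hermitian module over the complex Clifford algebra of $\R^n\oplus\R^{n+1}$. It has dimension $2^n$. Put
\[
S=P_{\mathrm{Spin}}(M,\gamma)\times_{\mathrm{Spin}(n)}W .
\]
Vectors $e\in TM$ act on $S$ by skew-adjoint maps with $e^2=-|e|_\gamma^2$. For $y\in\R^{n+1}$, let $c(y)$ be $\ii$ times Clifford multiplication by $y$. This is a self-adjoint endomorphism of $S$ which anticommutes with $TM$ and satisfies $c(y)^2=|y|^2$.

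\begin{lem}\label{algebra}
Let $(e_1,\dots,e_n)$ and $(\eps_0,\dots,\eps_n)$ be orthonormal bases of $(T_xM,\gamma)$ and $\R^{n+1}$. Then the $P_i=e_ic(\eps_i)$, $1\le i\le n$, are commuting self-adjoint involutions, and their common $(-1)$-eigenspace is a line. On this line $c(\eps_0)$ acts by a sign. The sign depends only on the orientations of the two bases, and it changes if one of them is reversed.
\end{lem}

\begin{proof}
The first claim is immediate. Since $e_i$ anticommutes with $P_i$ and commutes with the other $P_j$, all $2^n$ joint eigenspaces have the same dimension, which must be one. The involution $c(\eps_0)P_1\cdots P_n$ is a fixed multiple of the Clifford product of the $2n+1$ basis vectors. This product is central and equals plus or minus the volume element, according to the orientation.
\end{proof}

We realise the spin geometry of $g$ on $S$ as in \cite{LL} and \cite[Section 4]{CHS}. Let $b_g$ be the positive $\gamma$-self-adjoint endomorphism of $TM$ with $g(b_g\cdot,b_g\cdot)=\gamma$. For a local $\gamma$-orthonormal frame $(e_i)$, put $e_i^g=b_ge_i$, and let $\omega_{ji}$ be the Levi-Civita connection forms of $g$ in the frame $(e_i^g)$. In the induced trivialisation of $S$, set
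\[
\nabla=d+\omega,\quad\omega=\tfrac12\sum_{i<j}\omega_{ji}\,e_ie_j,\qquad\nabla_i=\nabla_{e_i^g},\qquad D=\sum_ie_i\nabla_i .
\]
The connection $\nabla$ is metric, and each $c(y)$ is parallel. The form $\omega$ is affine in $\partial g$ with coefficients smooth in $(x,g)$. The twistor operator $\Tw_i\psi=\nabla_i\psi+\frac1ne_iD\psi$ satisfies the pointwise identities
\begin{equation}\label{twistor}
\sum_ie_i\Tw_i\psi=0,\qquad|\nabla\psi|^2=|\Tw\psi|^2+\tfrac1n|D\psi|^2 .
\end{equation}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$-norm and inner product of the metric in use.

Let $\Core=L^\infty\cap W^{1,2}(M,S)$. By $(*)$, the section $\nabla\psi\in L^2$ depends continuously on $(g,\psi)$ for bounded convergence in $W^{1,2}$. Smooth approximation therefore shows that $D$ is symmetric on $\Core$ and satisfies the Schr\"odinger--Lichnerowicz formula $\|D\psi\|^2=\|\nabla\psi\|^2+\frac14\pair{\scal_g,|\psi|^2}$. Hence
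\begin{equation}\label{SL}
\|D\psi\|^2\ge\|\nabla\psi\|^2+\tfrac\kappa4\|\psi\|^2 .
\end{equation}
From now on $D$ denotes the closure of this operator, and $\Dom$ its domain with the graph norm.

\begin{lem}\label{domain}
Every $\psi\in\Dom$ lies in $W^{1,1}$ and satisfies $\nabla\psi\in L^2$, $D\psi=\sum e_i\nabla_i\psi$ and \eqref{SL}. The pointwise inner product of two elements of $\Dom$ lies in $W^{1,1}$ and obeys the Leibniz rule. The inclusion $\Dom\to L^2$ is compact.
\end{lem}

\begin{proof}
Let $\psi_j\in\Core$ converge to $\psi$ in $\Dom$. By \eqref{SL}, $\nabla\psi_j$ converges in $L^2$. Thus $d\psi_j=\nabla\psi_j-\omega\psi_j$ converges locally in $L^1$. This gives the first two assertions and shows that $\Dom\to W^{1,1}$ is bounded. Since $|d|\psi||\le|\nabla\psi|$, the Sobolev inequality shows that $\Dom\to L^{2n/(n-2)}$ is bounded. Compactness follows by interpolation from the compactness of $W^{1,1}\to L^1$.
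\end{proof}

\begin{thm}\label{selfadjoint}
The operator $D\colon\Dom\to L^2(M,S)$ is self-adjoint and has compact resolvent.
\end{thm}

The proof rests on a weighted estimate whose constant does not depend on the metric.

\begin{lem}\label{weighted}
Let $0<\beta<\frac n{n-1}$ and $K>0$. For every smooth metric and every $\psi\in W^{1,2}(M,S)$ we have, with $t=|\psi|$,
\[
\int_{\{2K\le t\le3K\}}|\nabla\psi|^2\le C(n,\beta)\int_{\{t>K\}}\Bigl(\frac Kt\Bigr)^{\beta}\bigl(|D\psi|^2+\scal_-\,t^2\bigr).
\]
\end{lem}

\begin{proof}
By \eqref{twistor}, $|\Tw_1\psi|^2\le(n-1)\sum_{i\ge2}|\Tw_i\psi|^2$, and so $|\Tw_1\psi|^2\le\frac{n-1}n|\nabla\psi|^2$. Choosing $e_1^g$ in the direction of the gradient of $t$ gives the well-known refined Kato inequality (compare \cite{CGH})
\begin{equation}\label{Kato}
|dt|\le\sqrt{\tfrac{n-1}n}\,|\nabla\psi|+\tfrac1n|D\psi|\qquad\text{a.e.}
\end{equation}
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. The function $\eta(t)=\zeta(t/K)(K/t)^{\beta/2}$ vanishes for $t\le K$ and satisfies
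\[
t\eta'\ge-\tfrac\beta2\eta,\qquad\eta+t|\eta'|\le C(K/t)^{\beta/2}.
\]
The section $\chi=\eta(t)\psi$ lies in $W^{1,2}$, and
\begin{align*}
|\nabla\chi|^2&=\eta^2|\nabla\psi|^2+2t\eta\eta'|dt|^2+(t\eta')^2|dt|^2,\\
|D\chi|^2&\le\eta^2|D\psi|^2+2t\eta|\eta'|\,|dt|\,|D\psi|+(t\eta')^2|dt|^2 .
\end{align*}
We subtract and use \eqref{Kato}, $\beta\frac{n-1}n<1$ and Young's inequality. For some $c=c(n,\beta)>0$,
\begin{align*}
|\nabla\chi|^2-|D\chi|^2&\ge\eta^2\bigl(|\nabla\psi|^2-\beta|dt|^2-|D\psi|^2\bigr)-2t\eta|\eta'|\,|\nabla\psi|\,|D\psi|\\
&\ge c\,\eta^2|\nabla\psi|^2-C(\eta+t|\eta'|)^2|D\psi|^2 .
\end{align*}
The integral of the left hand side is $-\frac14\int\scal\,\eta^2t^2$. Since $\eta^2\ge3^{-\beta}$ on $[2K,3K]$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selfadjoint}]
By Proposition \ref{mollify} or \ref{smoothing}, there are $p>3-\frac2n$ and smooth metrics $g_j$ with the following properties. They are uniformly equivalent to $\gamma$, they converge to $g$ in measure and weakly in $W^{1,2}$, and
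\[
h_j:=(\scal_{g_j}-\kappa)_-\to0\quad\text{in }L^{p/2}.
\]
In case (ii) of Definition \ref{adm} we have $h_j=0$ and simply take $p=3$ here. Put $\beta=\frac2{p-1}$. Then
\begin{equation}\label{exponents}
0<\beta<\frac n{n-1},\qquad(2-\beta)\,\frac p{p-2}=2+\beta .
\end{equation}

Fix a smooth section $\varphi$ with $|\varphi|\le1$ and an integer $m\ge1$. We will find $\chi\in\Core$ with
\begin{equation}\label{goal}
\|(D+\ii)\chi-\varphi\|^2\le C/m .
\end{equation}
Here and below $C$ is independent of $m$ and $j$. Thus $D+\ii$ has dense range, and the same argument applies to $D-\ii$. So $D$ is self-adjoint, and its resolvent is compact by Lemma \ref{domain}.

In Steps 1 to 3 we work with the metric $g_j$ and its Dirac operator $D_j$. The symbol $o(1)$ refers to $j\to\infty$ with $m$ fixed.

\medskip\noindent\underline{Step 1:} Put $\delta=4^{-m\beta}/m$, and choose $\Lambda_j\ge1$ with $\Lambda_j^{-\beta}\|h_j\|_{L^\infty}\to0$. We claim that there is $\psi=\psi_j\in W^{1,2}(M,S)$ with
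\begin{equation}\label{damped}
D_j\psi+\ii(1+V)\psi=\varphi,\qquad V=\delta\min(|\psi|,\Lambda_j)^\beta .
\end{equation}
For any measurable function $0\le V\le\delta\Lambda_j^\beta$, taking imaginary parts of inner products shows that $D_j+\ii(1+V)$ and its adjoint are bounded below by $1$. So the linear equation has a unique solution $\psi_V$. It satisfies $\|\psi_V\|\le\|\varphi\|$ and $\|\psi_{V'}-\psi_V\|\le\|(V-V')\psi_V\|$, and for fixed $j$ it is bounded in $W^{1,2}$ independently of $V$. Therefore the map $\sigma\mapsto\psi_V$ with $V=\delta\min(|\sigma|,\Lambda_j)^\beta$ is continuous on $L^2(M,S)$ and has relatively compact image. Schauder's fixed point theorem gives \eqref{damped}.

Write $t=|\psi|$. Pairing \eqref{damped} with $\psi$ and taking imaginary parts gives
\begin{equation}\label{absorb}
\int(1+V)\,t^2\le\|\varphi\|^2\le C .
\end{equation}

\medskip\noindent\underline{Step 2:} We find $K=K_j\in\{2^{m+1},2^{m+2},\dots,2^{2m}\}$ with
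\begin{equation}\label{layer}
\int_{\{2K\le t\le3K\}}|\nabla\psi|^2\le C/m+o(1).
\end{equation}
The sum of $(K/t)^\beta$ over all powers of two $K<t$ is at most $(1-2^{-\beta})^{-1}$. By \eqref{absorb}, one of the $m$ allowed values of $K$ therefore satisfies
\[
\int_{\{t>K\}}(K/t)^\beta\,t^2\le C/m .
\]
Since $V\le\delta t^\beta$ and $\delta K^\beta\le1/m$, we also have
\[
K^\beta\int V^2t^{2-\beta}\le\delta K^\beta\int Vt^2\le C/m .
\]
Finally, \eqref{absorb} gives $\int_{\{t\le\Lambda_j\}}t^{2+\beta}\le C/\delta$. By H\"older's inequality and \eqref{exponents},
\[
\int h_j\,t^{2-\beta}\le\|h_j\|_{L^{p/2}}\,(C/\delta)^{1-2/p}+C\Lambda_j^{-\beta}\|h_j\|_{L^\infty}=o(1).
\]
On $\{t>K\}$ we have $|\varphi|\le t$, and hence $|D_j\psi|^2+(\scal_{g_j})_-t^2\le C(1+V^2+h_j)t^2$. Lemma \ref{weighted} and the three displayed estimates prove \eqref{layer}.

\medskip\noindent\underline{Step 3:} Fix a smooth $\xi\colon[0,\infty)\to[0,1]$ with $\xi=1$ on $[0,2]$ and $\xi=0$ on $[3,\infty)$. Put $\chi_j=\xi(t/K)\psi$. Then $|\chi_j|\le3\cdot4^m$, and
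\[
(D_j+\ii)\chi_j-\varphi=\bigl(\xi(t/K)-1\bigr)\varphi-\ii V\chi_j+K^{-1}\xi'(t/K)\sum_idt(e_i^{g_j})\,e_i\psi .
\]
The squared norm of the first term is at most $\vol\{t>2K\}\le C4^{-m}$. That of the second is at most $\delta(3K)^\beta\int Vt^2\le C/m$. The third term is controlled by \eqref{layer}. Thus
\begin{equation}\label{approx}
\|(D_j+\ii)\chi_j-\varphi\|^2\le C/m+o(1).
\end{equation}

\medskip\noindent\underline{Step 4:} Let $j\to\infty$. The sections $\chi_j$ are bounded in $L^\infty$, the $D_j\chi_j$ in $L^2$, and the $(\scal_{g_j})_-$ in $L^1$. The Schr\"odinger--Lichnerowicz formula for $g_j$ therefore bounds the covariant derivatives of the $\chi_j$ in $L^2$. The connection forms are bounded in $L^2$ too, so $(\chi_j)$ is bounded in $W^{1,2}$. A subsequence converges a.e.\ and weakly in $W^{1,2}$ to some $\chi\in\Core$. By $(*)$, $D_j\chi_j\to D\chi$ weakly in $L^2$. Hence \eqref{approx} implies \eqref{goal}.
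\end{proof}

\section{A spectral flow formula for the degree}\label{sec:flow}

Let $A_0,A_1$ be bounded self-adjoint operators such that $D+A_0$ and $D+A_1$ are invertible. By Theorem \ref{selfadjoint}, the spectral flow $\sfl(D+A_0,D+A_1)$ is defined. It is the net number of eigenvalues of $D+A_t$ which cross zero upwards along a norm continuous path $A_t$ of bounded self-adjoint operators. We use the following standard properties, see \cite{BLP}. The spectral flow is homotopy invariant, and hence independent of the path. It is additive under concatenation and direct sums, and it vanishes for invertible paths. If only one operator on the path has a kernel, then $|\sfl|$ is at most the dimension of that kernel.

For a Lipschitz map $v\colon M\to\R^{n+1}$, consider the bounded self-adjoint endomorphism
\[
Z_v=\sum_ie_i\,c\bigl(dv(e_i^g)\bigr).
\]
Multiplication by $c(v)$ preserves $\Core$, and $Dc(v)+c(v)D=Z_v$ on $\Core$. Both statements extend to $\Dom$. Consequently
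\begin{equation}\label{square}
\|(D+c(v))\psi\|^2=\|D\psi\|^2+\bigl\||v|\psi\bigr\|^2+(Z_v\psi,\psi),\qquad\psi\in\Dom .
\end{equation}
In particular, $D+\lambda c(v)$ is invertible whenever $\lambda\min|v|^2>\|Z_v\|_{L^\infty}$. If $\kappa>0$, then \eqref{SL} and \eqref{square} show that $D+c(v)$ is invertible for every constant $v$.

\begin{thm}\label{flow}
Let $\kappa>0$ and let $f\colon M\to\Sph^n$ be Lipschitz. Then, for all large $\lambda$,
\[
|\sfl(D,D+\lambda c(f))|=|\deg f| .
\]
\end{thm}

The proof is a localisation in the manner of Witten \cite{Wit}, carried out at points where $g$ is infinitesimally Euclidean. Call $x\in M$ \emph{good} if, in a chart, $x$ is a Lebesgue point of $g$ and the averages of $|\partial g|^2$ over small balls centred at $x$ are bounded. Almost every point is good.

\begin{proof}
\underline{Step 1:} By \eqref{square}, for large $\lambda$ the spectral flow is unchanged by Lipschitz homotopies of $f$ in $\R^{n+1}\setminus\{0\}$. So we may assume that $f$ is smooth. Choose a pair of regular values $\pm z\in\Sph^n$, identify $z^\perp$ with $\R^n$ by an orthonormal basis $(\eps_i)$, and write
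\[
f=az+w,\qquad a\colon M\to[-1,1],\quad w\colon M\to\R^n,\qquad\tau=c(z).
\]
The zeros $x_1,\dots,x_k$ of $w$ are nondegenerate, and $a(x_l)=\pm1$. Diffeomorphisms isotopic to the identity can have arbitrary distinct values and arbitrary orientation preserving differentials at finitely many points. After composing $f$ with one, we may assume that each $x_l$ is good and that $dw\colon(T_{x_l}M,g)\to\R^n$ is an isometry. Let $\sigma_l=\pm1$ be its orientation sign. Then
\begin{equation}\label{degree}
\sum_{a(x_l)=-1}\sigma_l=\pm\deg f .
\end{equation}

Put $Q_\lambda=\lambda^{-1/2}(D+\lambda c(w))$. By \eqref{SL} and \eqref{square},
\begin{equation}\label{confine}
\|Q_\lambda\psi\|^2\ge\lambda^{-1}\|\nabla\psi\|^2+\lambda\bigl\||w|\psi\bigr\|^2-C\|\psi\|^2 .
\end{equation}

\medskip\noindent\underline{Step 2:} Near $x_l$, use $y=\lambda^{1/2}w$ as coordinates, trivialise $S$ by a smooth frame, and multiply sections by $\lambda^{-n/4}$. Then $Q_\lambda$ takes the form
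\[
\sum_iA^i_\lambda(y)\Bigl(\frac\partial{\partial y^i}+\omega_{\lambda,i}(y)\Bigr)+c(y).
\]
Let $(e_i)$ be the $\gamma$-orthonormal basis of $T_{x_l}M$ with $dw(e_i^g)=\eps_i$. Since $x_l$ is good, $A^i_\lambda\to e_i$ and the volume density tends to $1$, locally in measure and with uniform bounds. Moreover, the mean of $|\omega_{\lambda,i}|^2$ over any ball about $0$ in the chart is at most $C/\lambda$.

The limit operator $Q=\sum e_i\,\partial/\partial y^i+c(y)$ on $\R^n$ satisfies
\[
Q^2=-\Delta+|y|^2+\sum_ie_ic(\eps_i).
\]
By Lemma \ref{algebra} and expansion in Hermite functions, $Q^2\psi=\alpha\psi$ has a non-zero distributional solution in $L^2$ only for $\alpha\in\{0,2,4,\dots\}$. For $\alpha=0$ the solutions are the multiples of $\pi^{-n/4}e^{-|y|^2/2}\xi_l$, which lies in $\ker Q$. Here $\xi_l$ is a unit vector with $\tau\xi_l=\sigma\sigma_l\xi_l$, and the sign $\sigma$ does not depend on $l$.

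Multiply these Gaussians by fixed cut-off functions on $M$ which have disjoint supports and equal $1$ near the $x_l$. We obtain smooth sections $\varphi_{l,\lambda}$ of $S$. The properties of the coefficients give
\begin{equation}\label{quasi}
\|\varphi_{l,\lambda}\|\to1,\qquad\|Q_\lambda\varphi_{l,\lambda}\|\to0\qquad(\lambda\to\infty).
\end{equation}

\medskip\noindent\underline{Step 3:} Let $E_\lambda$ be the spectral subspace of $Q_\lambda$ for $[-1,1]$. We claim that $\|Q_\lambda|_{E_\lambda}\|\to0$, and that for large $\lambda$ the space $E_\lambda$ has an orthonormal basis of the form $\varphi_{l,\lambda}+o(1)$, $1\le l\le k$.

Consider unit eigenvectors $\psi_\lambda$ with eigenvalues $\nu_\lambda\to\nu\in[-1,1]$ along a sequence $\lambda\to\infty$. For fixed $R$ and large $\lambda$, the set $\{\lambda|w|^2\le R^2\}$ is the union of the $k$ coordinate balls $\{|y|\le R\}$. By \eqref{confine}, the integral of $|\psi_\lambda|^2$ over its complement is at most $C/R^2$. Also by \eqref{confine}, the rescaled covariant derivatives are bounded in $L^2$.

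As in Lemma \ref{domain}, the rescaled sections are therefore locally bounded in $W^{1,1}$ and in $L^{2n/(n-2)}$. A subsequence converges locally in $L^2$ to sections $\psi^l$ on $\R^n$ with $\sum_l\|\psi^l\|^2=1$. Since $\omega_{\lambda,i}\psi_\lambda\to0$ locally in $L^1$, the covariant derivatives converge locally weakly in $L^2$ to $\partial\psi^l/\partial y^i$. By $(*)$ we get $Q\psi^l=\nu\psi^l$. Hence $\nu=0$, and each $\psi^l$ is a multiple of the Gaussian.

It follows that the eigenvalues in $[-1,1]$ tend to zero, and that the distance of the corresponding unit eigenvectors from the span of the $\varphi_{l,\lambda}$ tends to zero uniformly. In particular $\dim E_\lambda\le k$ for large $\lambda$. On the other hand, the distance of $\varphi_{l,\lambda}$ from $E_\lambda$ is at most $\|Q_\lambda\varphi_{l,\lambda}\|$. Together with \eqref{quasi}, this proves the claim.

\medskip\noindent\underline{Step 4:} For $t\in[0,1]$ and $0\le\mu\le\lambda^{1/2}$, put $a_t=(1-t)a+t$ and $T_{\mu,t}=Q_\lambda+\mu a_t\tau$. Since $\tau$ anticommutes with $c(w)$,
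\begin{equation}\label{T}
\|T_{\mu,t}\psi\|^2\ge\|Q_\lambda\psi\|^2+\mu^2\|a_t\psi\|^2-C\mu\lambda^{-1/2}\|\psi\|^2 .
\end{equation}
For $t=0,1$ we have $|w|^2+a_t^2\ge1$. By \eqref{confine}, the right hand side is then at least $(\mu^2-2C)\|\psi\|^2$. Put $\mu_0=(2C+1)^{1/2}$. Then $T_{\mu,0}$ and $T_{\mu,1}$ are bounded below by $1$ for $\mu_0\le\mu\le\lambda^{1/2}$.

For $\mu=\lambda^{1/2}$ these two operators equal $\lambda^{-1/2}(D+\lambda c(f))$ and $\lambda^{-1/2}(D+\lambda c(z+w))$. The operator $D+\lambda c(z+w)$ is joined to $D$ through invertible operators, by first shrinking $w$ and then $z$ to zero. Hence $-\sfl(D,D+\lambda c(f))$ is the spectral flow of $t\mapsto T_{\mu_0,t}$.

Uniformly in $t$ we have $a_t\tau\varphi_{l,\lambda}=\sigma\sigma_la_t(x_l)\varphi_{l,\lambda}+o(1)$ in $L^2$. By Step 3, the off-diagonal part of $T_{\mu_0,t}$ with respect to $E_\lambda\oplus E_\lambda^\perp$ thus has norm $o(1)$. It can be removed without changing the spectral flow. By \eqref{T}, the block on $E_\lambda^\perp$ is bounded below by $1-o(1)$ for all $t$. The block on $E_\lambda$ is
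\[
\operatorname{diag}\bigl(\mu_0\,\sigma\sigma_l\,a_t(x_l)\bigr)_{1\le l\le k}+o(1).
\]
Its spectral flow is $\sigma\sum_{a(x_l)=-1}\sigma_l$, and \eqref{degree} finishes the proof.
\end{proof}

\section{A self-similar metric of positive scalar curvature}\label{sec:cantor}

Let $B_r(x)\subset\R^n$ denote open balls, $B_r=B_r(0)$, and let $I$ be the Euclidean metric. We regard metrics on subsets of $\R^n$ as matrix valued functions. Recall that for $v>0$ the scalar curvature of $v^{4/(n-2)}\gamma$ is
\begin{equation}\label{conformal}
v^{-\frac{n+2}{n-2}}\Bigl(-\tfrac{4(n-1)}{n-2}\Delta_\gamma v+\scal_\gamma v\Bigr).
\end{equation}
The function
\[
u(x)=1-|x|^{1-n}
\]
satisfies $\Delta u=-(n-1)|x|^{-n-1}<0$. So $u^{4/(n-2)}I$ has positive scalar curvature on $\{|x|>1\}$, but it degenerates on the unit sphere. We will replace this sphere by many small copies of the same picture, and iterate. Three elementary tools are needed.

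First, fix a smooth even convex function $\vartheta$ with $\vartheta(t)=|t|$ for $|t|\ge1$. For $\eta>0$ define $\rmax_\eta(v_1,v_2)$ and $\rmin_\eta(v_1,v_2)$ as $\frac12\bigl(v_1+v_2\pm\eta\,\vartheta(\frac{v_1-v_2}\eta)\bigr)$. They agree with $\max$ and $\min$ where $|v_1-v_2|\ge\eta$. Everywhere, $0\le\rmax_\eta-\max\le\eta/2$ and $0\le\min-\rmin_\eta\le\eta/2$. Their Laplacians are
\begin{equation}\label{maxmin}
\theta\,\Delta v_1+(1-\theta)\Delta v_2\pm\frac{\vartheta''}{2\eta}\,|d(v_1-v_2)|^2
\end{equation}
for some function $\theta$ with values in $[0,1]$.

Second, fix a smooth $b\colon[0,\infty)\to[0,\infty)$ which is constant near $0$, vanishes on $[7,\infty)$, and satisfies
\[
b'\le0\ \text{ and }\ b''+2nb'\ge0\ \text{ on }[1,\infty),\qquad b''+2nb'\ge2\ \text{ on }[1,6].
\]
On $[1,7)$ one can take a large multiple of $\exp(-100n/(7-r))$. Let $s>0$, and let $r$ be a function with $|dr|^2\ge\frac12$ and $\Delta r\le n/r$ on $\{s\le r\le7s\}$, such as the Euclidean distance from a point. There we have $s^2\Delta(b(r/s))\ge\frac12b''+nb'$. Hence
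\begin{equation}\label{bump}
\Delta\bigl(b(r/s)\bigr)\ge0\ \text{ for }r\ge s,\qquad\Delta\bigl(b(r/s)\bigr)\ge s^{-2}\ \text{ for }s\le r\le6s .
\end{equation}
By comparing volumes, there is $C_1=C_1(n)$ such that $\sum_ib(r_i/s)\le C_1$ whenever the $r_i$ are the distances from the points of a $6s$-separated set. This holds in $\R^n$, and in any closed smooth Riemannian $n$-manifold once $s$ is small.

We now fix constants which depend only on $n$:
\[
C_0=(n+3)^2\max\vartheta'',\quad\ell=(C_0+1)C_1+5,\quad L=\ell+2n+2,\quad A=2(L+1).
\]
Define $R\in(1,2)$ by $A(1-R^{1-n})=\frac14$. The third tool inserts a copy of $u$ into a given function.

\begin{lem}\label{insert}
Let $s,\sigma>0$, and let $v_0$ be smooth on $\{Rs\le|x|\le2s\}$ with $\sigma\le v_0\le L\sigma$. Then there is a smooth function $v$ on this annulus which equals $v_0$ near the outer boundary, equals $A\sigma u(x/s)$ near the inner boundary, and satisfies
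\[
\sigma/4\le v\le L\sigma,\qquad\Delta v\le\max\bigl(\Delta v_0,\,-2^{-n}\sigma s^{-2}\bigr).
\]
\end{lem}

\begin{proof}
Put $U=A\sigma u(x/s)$ and $v=\rmin_{\sigma/2}(v_0,U)$. On the outer boundary, $U\ge(L+1)\sigma\ge v_0+\sigma$. Where $U\le\sigma/2$, in particular near the inner boundary, we have $v=U\ge\sigma/4$. Elsewhere $v\ge\sigma/2-\sigma/4$. The bound on $\Delta v$ follows from \eqref{maxmin}.
\end{proof}

\begin{prop}\label{block}
Let $2\le p<3-\frac2n$. There are a bounded $W^{1,p}$-metric $k$ on $\bar B_R$ and a Cantor set $Y\subset B_R$ of Minkowski dimension less than $n-p$ with the following properties.
\begin{enumerate}[(a)]
\item $k=u^{4/(n-2)}I$ near $\partial B_R$.
\item Outside $Y$, the metric $k$ is smooth and $\scal_k$ has a positive lower bound.
\item There are smooth functions $\theta_m\colon\bar B_R\to[0,1]$, equal to $1$ near $\partial B_R$ and to $0$ near $Y$, with $\theta_m\to1$ in $W^{1,p}$.
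\end{enumerate}
\end{prop}

\begin{proof}
Let $s>0$ be small. In Steps 1 and 2, $C$ depends only on $n$.

\medskip\noindent\underline{Step 1:} On $\bar B_R$, put
\[
U=\rmax_s\bigl(u,\ s(\ell-|x|^2)\bigr),\qquad\Sigma=\bigl\{|u-s(\ell-|x|^2)|\le s\bigr\}.
\]
The function $U$ equals $s(\ell-|x|^2)$ near $0$, so it is smooth, and $U\ge(\ell-4)s$. On $\Sigma$ we have $0\le u\le(\ell+1)s$, and hence $\Sigma\subset\{1\le|x|\le1+Cs\}$. By \eqref{maxmin}, $\Delta U<0$ outside $\Sigma$ and $\Delta U\le C_0/s$ on $\Sigma$.

Let $x_1,\dots,x_N$ be a maximal $6s$-separated subset of $\Sigma$. Then $2\le N\le Cs^{1-n}$. Put
\[
v_0=U-(C_0+1)\,s\sum_ib(|x-x_i|/s).
\]
We have $v_0\ge s$ by the choice of $\ell$, and $v_0=u$ near $\partial B_R$ for small $s$. By \eqref{bump}, $\Delta v_0<0$ outside $\bigcup_iB_s(x_i)$. Since $|du|\le n$ near the unit sphere, $v_0\le U\le Ls$ on each $\bar B_{2s}(x_i)$.

Apply Lemma \ref{insert} with $\sigma=s$ around each $x_i$. We obtain a smooth function $v>0$ with $\Delta v<0$ on $P=\bar B_R\setminus\bigcup_iB_{Rs}(x_i)$. It equals $u$ near $\partial B_R$, and $v(x_i+sy)=As\,u(y)$ for $|y|$ close to $R$. By \eqref{conformal}, the metric $v^{4/(n-2)}I$ has positive scalar curvature on the compact set $P$.

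\medskip\noindent\underline{Step 2:} Near each inner boundary of $P$, this metric is isometric to the metric $u^{4/(n-2)}I$ just outside $\partial B_R$, with lengths multiplied by
\[
\rho=(As)^{2/(n-2)}s .
\]
We have
\[
N\rho^{n-p}\le Cs^{1-n+\frac{n(n-p)}{n-2}}=Cs^{\frac{3n-2-np}{n-2}} .
\]
The exponent is positive precisely because $p<3-\frac2n$. Fix $s$ so small that $\rho<s$ and $N\rho^{n-p}<1$.

Let $T_i(y)=x_i+\rho y$ and $P'=\bar B_R\setminus\bigcup_iT_i(B_R)$. Choose a diffeomorphism $\Psi\colon P'\to P$ which is the identity outside the balls $B_{2s}(x_i)$, is radial about $x_i$ inside them, and satisfies $\Psi(x_i+\rho y)=x_i+sy$ for $|y|$ close to $R$. The metric $k=\Psi^*(v^{4/(n-2)}I)$ on $P'$ satisfies (a). Near the inner boundaries, its coefficient matrix is
\begin{equation}\label{match}
k(T_iy)=u(y)^{4/(n-2)}I .
\end{equation}

\medskip\noindent\underline{Step 3:} The attractor $Y$ of the similarities $T_i$ is a Cantor set of Minkowski dimension $\log N/\log(1/\rho)<n-p$. Its complement in $\bar B_R$ is the union of the pieces $T(P')$, where $T$ runs through the compositions of the $T_i$. A piece has \emph{generation} $m\ge0$ if $T$ has $m$ factors.

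Extend the coefficient matrix $k$ by $k\circ T=k$. By (a) and \eqref{match}, the extension is smooth outside $Y$. It is a bounded metric, because it takes the same values as on $P'$. On a piece of generation $m$, the metric is that of $P'$ with lengths multiplied by $\rho^m\le1$. This proves (b).

Choose a smooth $\theta\colon P'\to[0,1]$ which is $1$ near the outer boundary and $0$ near the inner ones. Let $\theta_m$ be $1$ on the generations before $m$, equal to $\theta\circ T^{-1}$ on the pieces of generation $m$, and $0$ elsewhere. By scaling,
\[
\int|d\theta_m|^p=(N\rho^{n-p})^m\int_{P'}|d\theta|^p\to0,\qquad
\int_{B_R\setminus Y}|\partial k|^p=\sum_{m\ge0}(N\rho^{n-p})^m\int_{P'}|\partial k|^p<\infty .
\]
This proves (c). It also shows that the smooth tensors $\theta_mk$ converge in $W^{1,p}$, so that $k\in W^{1,p}$.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{sec:proofs}

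\begin{proof}[Proof of Theorem \ref{A}]
We apply Sections \ref{sec:dirac} and \ref{sec:flow} with $\kappa=n(n-1)$. At a point where $f$ is differentiable, a singular value decomposition gives a $\gamma$-orthonormal basis $(e_i)$ of $T_xM$, an orthonormal basis $(\eps_1,\dots,\eps_n)$ of $f(x)^\perp$ and numbers $\mu_i\ge0$ with $df(e^g_i)=\mu_i\eps_i$. In the notation of Lemma \ref{algebra}, with $\eps_0=f(x)$, we have $Z_f=\sum_i\mu_iP_i$. In particular, $Z_f$ commutes with $c(f)$.

We evaluate the non-zero spectral flow of Theorem \ref{flow} along two paths. The first combines Llarull's curvature estimate with a family of connections, as in \cite{LSW,Bar,CHSS}; see also \cite{LZ} for a uniform treatment of both parities in the smooth case.

\medskip\noindent\underline{Step 1:} We show that $df$ is an isometry a.e. For $0\le s\le\frac12$, put
\[
\nabla^s_X=\nabla_X+s\,c(f)\,c(df(X)),\qquad D_s=\sum_ie_i\nabla^s_i=D-s\,c(f)Z_f .
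\]
The added connection term is bounded and skew-adjoint, and it commutes with Clifford multiplication by $TM$. For smooth $f$, it contributes $s(1-s)[c(df(X)),c(df(Y))]$ to the curvature. For smooth $g$, $f$ and $\psi$, the twisted Schr\"odinger--Lichnerowicz formula \cite[Section II.8]{LM} therefore gives
\[
\|D_s\psi\|^2\ge\|\nabla^s\psi\|^2+\tfrac14\pair{\scal_g,|\psi|^2}-s(1-s)\int\sum_{i\ne j}\mu_i\mu_j|\psi|^2 .
\]
Approximate $g$ and $\psi\in\Core$ boundedly in $W^{1,2}$. Approximate $f$ uniformly and in $W^{1,2}$ by smooth maps to $\Sph^n$ with a common Lipschitz bound. By $(*)$, the inequality passes to the limit. Using the curvature bound and then the density of $\Core$, we obtain for all $\psi\in\Dom$ that
\begin{equation}\label{Ds}
\|D_s\psi\|^2\ge\|\nabla^s\psi\|^2+\int\Bigl(\tfrac14n(n-1)-s(1-s)\sum_{i\ne j}\mu_i\mu_j\Bigr)|\psi|^2 .
\end{equation}
The last integrand is non-negative, since $\mu_i\mu_j\le1$ for $i\ne j$.

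Suppose that all $D_s$ are invertible. From $Dc(f)+c(f)D=Z_f$ we see that $D_{1/2}$ anticommutes with $c(f)$. Hence
\[
\|(D_{1/2}+t\,c(f))\psi\|^2=\|D_{1/2}\psi\|^2+t^2\|\psi\|^2 .
\]
For $\lambda>\|Z_f\|_{L^\infty}$, the polygonal path with vertices $D$, $D_{1/2}$, $D_{1/2}+\lambda c(f)$ and $D+\lambda c(f)$ thus consists of invertible operators. This contradicts Theorem \ref{flow}.

So $D_s\psi=0$ for some $s$ and some $0\ne\psi\in\Dom$. By \eqref{Ds}, $\nabla^s\psi=0$, and by Lemma \ref{domain}, $|\psi|$ is a positive constant. Then \eqref{Ds} forces $\mu_i\mu_j=1$ a.e.\ for all $i\ne j$. As $n\ge3$, all $\mu_i$ equal $1$ a.e.

\medskip\noindent\underline{Step 2:} We show that $|\deg f|=1$ and that the sign of $\det df$ is constant a.e. By Step 1 and Lemma \ref{algebra}, at almost every $x$ we have $Z_f\ge-n$, and the kernel of $Z_f+n$ is a line $L_x$. On this line $c(f)$ acts by a sign $\omega(x)$, which equals the sign of $\det d_xf$ up to a global factor.

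From \eqref{twistor} and \eqref{SL} we get Friedrich's inequality \cite{Fri} in the form
\[
\|D\psi\|^2\ge\|\Tw\psi\|^2+\tfrac{n^2}4\|\psi\|^2 .
\]
Let $t\ge0$ and $0\ne\psi\in\ker(D+t\,c(f))$. Then \eqref{square} gives
\[
0\ge\|\Tw\psi\|^2+\bigl(t-\tfrac n2\bigr)^2\|\psi\|^2+t\,\bigl((Z_f+n)\psi,\psi\bigr).
\]
Hence $t=\frac n2$, $\Tw\psi=0$ and $\psi(x)\in L_x$ a.e. It follows that
\[
\nabla_i\psi=-\tfrac1ne_iD\psi=\tfrac12e_i\,c(f)\psi=\tfrac12\,\omega\,e_i\psi .
\]
Since $e_i$ is skew-adjoint, $d|\psi|^2=0$, and $|\psi|$ is constant.

By polarisation, any two elements of $\ker(D+\frac n2c(f))$ have constant pointwise inner product. They take values in the lines $L_x$, so this kernel has dimension at most one. Apply Theorem \ref{flow} to the path $t\mapsto D+t\,c(f)$. It shows that $|\deg f|=1$ and that a non-zero $\psi$ as above exists.

We conclude as in \cite[Section 6]{CHS}. The function $\langle c(f)\psi,\psi\rangle=\omega|\psi|^2$ lies in $W^{1,1}(M)$ by Lemma \ref{domain}, and it takes at most two values. As $M$ is connected, it is constant. So $df$ preserves orientation a.e.\ for one of the two orientations of $M$, and Proposition \ref{iso} completes the proof.
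\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Fix $k$ and $Y$ as in Proposition \ref{block}. Let $s>0$ be a new small parameter, and let $c$ denote positive constants independent of $s$. Choose a maximal $6s$-separated set $\{y_i\}$ in $(M,\gamma)$, and let $r_i$ be the $\gamma$-distance from $y_i$.

In normal coordinates $x$ about each $y_i$, interpolate between $I$ and $\gamma$ with a fixed cut-off function of $|x|/s$. This gives a smooth metric $\gamma_s$ which equals $I$ on each $\{r_i\le\frac52s\}$ and equals $\gamma$ outside the disjoint balls $\{r_i<3s\}$. It satisfies $\|\gamma_s-\gamma\|_{C^l}=O(s^{2-l})$ for $l=0,1,2$. Hence $\scal_{\gamma_s}$ is bounded independently of $s$. On $\{s\le r_i\le7s\}$ we have
\[
|dr_i|^2_{\gamma_s}=1+O(s^2),\qquad\Delta_{\gamma_s}r_i=\frac{n-1}{r_i}+O(s).
\]
For small $s$, \eqref{bump} therefore applies. The function $v_0=C_1+1-\sum_ib(r_i/s)$ satisfies $1\le v_0\le L$, and $\Delta_{\gamma_s}v_0\le-s^{-2}$ outside $\bigcup_i\{r_i<s\}$.

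Apply Lemma \ref{insert} with $\sigma=1$ around each $y_i$. On $M\setminus\bigcup_i\{r_i<Rs\}$ we obtain a smooth function $v$ with $\frac14\le v\le L$ and $\Delta_{\gamma_s}v\le-2^{-n}s^{-2}$, which equals $Au(x/s)$ near each boundary sphere. Define
\[
g_s=\begin{cases}v^{4/(n-2)}\gamma_s&\text{outside }\bigcup_i\{r_i<Rs\},\\[2pt] A^{4/(n-2)}\,k(x/s)&\text{on each }\{r_i\le Rs\}.\end{cases}
\]
By Proposition \ref{block}, $g_s$ is a bounded $W^{1,p}$-metric with $g_s\ge c\gamma$. It is smooth outside a finite disjoint union $Y_s$ of copies of $Y$. By \eqref{conformal} and Proposition \ref{block}(b), we have $\scal_{g_s}\ge cs^{-2}$ outside $Y_s$ for small $s$.

This bound also holds in the distributional sense on $M$. Indeed, Proposition \ref{block}(c) gives smooth functions $\theta_m\colon M\to[0,1]$ which vanish near $Y_s$ and converge to $1$ in $W^{1,2}$. For smooth $\varphi\ge0$ we get
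\[
\pair{\scal_{g_s},\varphi}=\lim_{m\to\infty}\int_M\scal_{g_s}\theta_m\varphi\,d\mu_{g_s}\ge cs^{-2}\int_M\varphi\,d\mu_{g_s}.
\]
With this constant $c$, the metric $g=\frac{c}{n(n-1)s^2}\,g_s$ satisfies $\scal_g\ge n(n-1)$. For small $s$ it also satisfies $g\ge\gamma$.
\end{proof}

\end{document}
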